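\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The Optimal Exponent for Correctors]{The Optimal Exponent for Correctors in the Stochastic Homogenization of Bellman and Isaacs Equations}
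\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the optimal algebraic rate for the approximate correctors of fully nonlinear uniformly parabolic and elliptic equations with a finite range of dependence. The exponent is $\min\{2,1+d/2\}$ in the parabolic case and $\min\{2,d/2,1+(d-1)\la/\La\}$ in the elliptic case. Every smaller exponent holds, at every matrix, for all convex or concave operators, and for nonconvex operators whose law is positively associated or contains two extremal phases. No differentiability of the operator is assumed. The proof is by compactness and rests on a Liouville theorem for equations with range of dependence zero.
\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a random uniformly elliptic operator with a finite range of dependence. As $\ve\to0$, the solutions of
\begin{equation}\label{het}
u^\ve_t+F(D^2u^\ve,x/\ve,t/\ve^2)=0
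\end{equation}
converge to solutions of a deterministic equation
\begin{equation}\label{hom}
u_t+\ol F(D^2u)=0.
\end{equation}
The basic measure of this convergence is the size of the \emph{approximate correctors}. For a symmetric matrix $M$, these solve
\begin{equation}\label{corr}
\begin{cases}
w^\ve_t+F(M+D^2w^\ve,x,t)=\ol F(M)&\text{in } Q_{1/\ve},\\
w^\ve=0&\text{on }\partial_pQ_{1/\ve},
\end{cases}
\end{equation}
and $\ol F(M)$ is the only constant for which $\ve^2w^\ve\to0$ uniformly. Lin and Smart \cite{LS} proved that $\ve^2w^\ve=O(\ve^\beta)$ for some $\beta>0$, after Armstrong and Smart \cite{AS} had done so for elliptic equations. Both arguments produce a small, unspecified exponent. In this article we show, for the classes of operators described below, that the optimal exponent is
\begin{equation}\label{beta}
\beta_*:=\begin{cases}
\min\{2,\,1+\frac d2\}&\text{for parabolic equations},\\[2pt]
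\min\{2,\,\frac d2,\,1+(d-1)\frac\la\La\}&\text{for elliptic equations},
\end{cases}
\end{equation}
where $\la\le\La$ are the ellipticity constants.

\subsection{Background and Discussion}
Qualitative homogenization of fully nonlinear equations in random media is due to Caffarelli, Souganidis and Wang \cite{CSW}, and to Lin \cite{Lin} in the parabolic case. Logarithmic rates were obtained in \cite{CS,Lin} and algebraic rates in \cite{AS,LS}.

Optimal exponents in nondivergence form have been available for linear equations. Armstrong and Lin \cite{AL} obtained $\min\{2,d/2\}$, with precise logarithmic corrections, for linear elliptic equations whose coefficients are local functions of independent variables. See \cite{GT,GST} for difference equations. The proof in \cite{AL} combines a concentration inequality with bounds on the Green's function, and its authors ask whether renormalization arguments like those of \cite{AKM,GO} have a counterpart in nondivergence form. For nonlinear equations in divergence form, optimal rates are proved in \cite{FN}.

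The linear method meets a basic obstacle for a general $F$. The relevant Green's function belongs to the linearized equation, whose coefficients are discontinuous functions of the Hessian of the solution. They have no evident mixing properties, and without mixing a Green's function in nondivergence form need not resemble that of the Laplacian. The third entry in \eqref{beta} shows that the obstacle is real. It comes from the fundamental solution of Pucci's equation (see \cite{ASS}), and it is smaller than the linear exponent when $d=3$ and $\La>4\la$, or $d\ge4$ and $\La>(d-1)\la$. Exponents of singular solutions also enter the estimates of \cite{FKS} for random boundary data.

We use neither Green's functions nor a concentration inequality. We argue by contradiction and rescaling, as in Simon's proof of the Schauder estimates \cite{Si}. Limits of environments whose range of dependence tends to zero were used by Gloria and Otto \cite{GO} in divergence form. Here the solutions are also divided by the size of their fluctuations, so the limit remains random and is not given by a differential operator. The main work is to show that no such limit exists.

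\subsection{Assumptions, and Statement of the Main Results}
We treat two cases together. In the parabolic case, $d\ge1$, $z=(x,t)$, $m:=d+1$ and $D:=d+2$. In the elliptic case, $d\ge2$, $z=x$, $m:=D:=d$, and every reference to time is to be deleted. Let $|z|:=\max\{|x|,|t|^{1/2}\}$. Let $\cM^+(M)$ and $\cM^-(M)$ be the maximum and minimum of $-\tr(aM)$ over $\la I\le a\le\La I$. The random function $F:\mathbb S^d\times\RR^m\to\RR$ satisfies the hypotheses of \cite{LS}:
\begin{itemize}
\item[(F1)] \emph{Finite range of dependence}: the restrictions of $F$ to two subsets of $\RR^m$ at distance at least $R_0$ are independent.
\item[(F2)] \emph{Stationarity}: the law of $F$ is invariant under $\ZZ^m$.
\item[(F3)] \emph{Uniform ellipticity}: $\cM^-(M-N)\le F(M,z)-F(N,z)\le\cM^+(M-N)$.
\item[(F4)] \emph{Boundedness and continuity}: $|F(0,z)|\le K_0$ and, for a deterministic modulus $\varrho$ and some $\varsigma>\frac12$,
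\[|F(M,z)-F(M,z')|\le\varrho\big((1+|M|)(|x-x'|+|t-t'|)^\varsigma\big).\]
\end{itemize}
No estimate will depend on $\varrho$ or $\varsigma$. In addition, we assume \emph{one} of the following.
\begin{itemize}
\item[(H1)] \emph{Convexity}: $F(\cdot,z)$ is almost surely convex for all $z$, or almost surely concave for all $z$.
\item[(H2)] \emph{Positive association}: any two events which are increasing for the pointwise order on $F$ are nonnegatively correlated.
\item[(H3)] \emph{Extremal phases}: there are i.i.d.\ variables $(\xi_k)_{k\in\ZZ^m}$ in a standard Borel space such that $F(\cdot,z)$ is a function of $(\xi_k)_{|k-z|<R_0/2}$. There are two values $\xi^\pm$, each of probability at least $\pi_0>0$, such that replacing any $\xi_k$ by $\xi^+$ never decreases $F$, and replacing it by $\xi^-$ never increases $F$.
\end{itemize}
Condition (H1) covers Bellman equations, and in particular linear ones. By Harris's inequality, (H2) holds when $F$ is a monotone function of independent real variables. Examples are $F_0(M)-f(z)$, with $F_0$ any uniformly elliptic operator and $f$ a random checkerboard, and Isaacs operators $\min_i\max_l\{-\tr(a_{il}M)+f_{il}(z)\}$ with independent checkerboard costs. Condition (H3) requires no order among the remaining phases. A checkerboard $\sum_k\chi(z-k)\xi_k(M)$ of arbitrary i.i.d.\ operators, with $\chi(\cdot-k)$ a smooth partition of unity, satisfies it once the operators $\cM^+ +K_0$ and $\cM^--K_0$ are given any positive probability.

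\begin{thm}\label{main}
Assume (F1)--(F4) and one of (H1), (H2), (H3). For every $\beta<\beta_*$ and $1\le p<\infty$ there is $C=C(d,\la,\La,R_0,\beta,p)$ such that, for all $M\in\mathbb S^d$ and $\ve\in(0,1]$,
\begin{equation}\label{mainest}
\EE\Big[\sup_{Q_{1/\ve}}|\ve^2w^\ve|^p\Big]^{1/p}\le C(K_0+|M|)\,\ve^\beta .
\end{equation}
Under (H3) the constant also depends on $\pi_0$.
\end{thm}

\begin{thm}\label{sharp}
There is $c=c(d,\la,\La)>0$ such that for every $\ve<c$, some law satisfying (F1)--(F4), (H1) and (H2), with $K_0=R_0=1$, has
\[\EE\Big[\sup_{Q_{1/\ve}}|\ve^2w^\ve|\Big]\ge c\,\ve^{\beta_*}\qquad\text{for }M=0 .\]
If $\beta_*=\min\{2,D/2\}$, one law serves for all $\ve$.
\end{thm}

Thus $\beta_*$ is the threshold for estimates whose constants, like those of \cite{AS,LS}, do not depend on the law. In particular, no larger exponent is possible for the correctors in those papers. Theorem \ref{main} also gives an explicit rate for boundary value problems. Call $U\subseteq Q_1$ \emph{admissible} if it is the product of an open time interval and a domain with a uniform exterior cone condition.

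\begin{cor}\label{bvp}
Under the assumptions of Theorem \ref{main}, let $u^\ve$ and $u$ solve \eqref{het} and \eqref{hom} in an admissible $U$, with $u^\ve=u$ on $\partial_pU$. If $u\in C^{2,\alpha}(\ol U)$ in the parabolic sense, $0<\alpha\le1$, and $0<\beta<\beta_*$, then
\[\EE\Big[\sup_U|u^\ve-u|^p\Big]^{1/p}\le C\big(K_0+\|u\|_{C^{2,\alpha}(\ol U)}\big)\,\ve^{\alpha\beta/(\alpha+\beta)},\]
where $C$ depends also on $U$ and $\alpha$.
\end{cor}

Several points remain open. We do not know whether (H1)--(H3) can be dropped; without them our argument gives a new proof of \eqref{mainest} for some $\beta>0$. We obtain all moments, but not the exponential tails of \cite{AS,LS}. The laws which produce the third entry of \eqref{beta} depend on $\ve$, and a fixed law may do better asymptotically. Finally, we do not claim that Corollary \ref{bvp} is sharp.

\subsection{Notation and Conventions}
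We write $rz:=(rx,r^2t)$, $Q_r(z):=\{y:|y-z|<r\}$ and $Q_r:=Q_r(0)$. The parabolic boundary is $\partial_pQ$. A radius is \emph{dyadic} if it lies in $2^\ZZ$, a point is dyadic if its coordinates are dyadic rationals, and a cylinder is dyadic if its radius and center are. Affine functions depend on $x$ only. We write $\|\cdot\|_Q$ for the supremum norm, $\|\cdot\|_p$ for the norm of $L^p(\PP)$, and
\[[w]_Q:=\inf\{\|w-\ell\|_Q:\ell\text{ affine}\}.\]

A \emph{jet} is a pair $j=(N,\tau)\in\mathbb S^d\times\RR$, and $q_j(x,t):=\frac12x\cdot Nx+\tau t$. We write $Jw(z)=j$ if $w(z+y)=\ell(y)+q_j(y)+o(|y|^2)$ with $\ell$ affine. For $\la I\le a\le\La I$, let
\[L_aj:=\tau-\tr(aN),\qquad \cP^+:=\max_aL_a,\qquad \cP^-:=\min_aL_a,\qquad\cC:=\{\cP^-\le0\le\cP^+\}.\]
We abbreviate $L_aJw$ and $\cP^\pm(Jw)$ to $L_aw$ and $\cP^\pm w$. The class $\cS_K(U)$ consists of the continuous viscosity solutions of $\cP^-w\le K$ and $\cP^+w\ge-K$, and $\cS:=\cS_0$.

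We use the following standard facts \cite{IL,CC,Wa,IS}.
\begin{itemize}
\item[(R1)] The equation $v_t+F(D^2v,z)=c$ is uniquely solvable in cylinders, for continuous boundary data. If $v$ is a subsolution, and $v'$ is a supersolution with right side $c'$, then $\cP^-(v-v')\le c-c'$.
\item[(R2)] The class $\cS$ is closed under locally uniform limits. It obeys the maximum principle, the Harnack inequality, interior H\"older estimates and barrier estimates at the boundary. Nonnegative solutions of $\cP^+w\ge0$ obey the weak Harnack inequality.
\item[(R3)] There is $\nu=\nu(d,\la,\La)\in(0,1]$ such that, for $w\in\cS(Q_1)$ and $r\le\frac14$,
\[\int_{Q_{1/2}}\big(r^{-2}[w]_{Q_r(z)}\big)^\nu+|Jw(z)|^\nu\,dz\le C\|w\|_{Q_1}^\nu .\]
This is the $W^{2,\nu}$ estimate. In the parabolic case, use \cite[Proposition 3.1]{Da} at the top of $Q_r(z)$.
\item[(R4)] A function in $\cS_K$ has a jet almost everywhere, and the viscosity inequalities hold at such points. If $w\in\cS_K(Q_r)\cap C(\ol Q_r)$, then
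\[\max_{\ol Q_r}w\le\max_{\partial_pQ_r}w+C(d,\la,\La)\,r^2\Big(r^{-D}\int_{Q_r}(\cP^-w)_+^m\Big)^{1/m}.\]
This is the pointwise form of the Alexandrov--Bakelman--Pucci--Krylov--Tso estimate; see \cite{CCKS,CKS,KW}.
\end{itemize}
We also record a consequence of (R4).
\begin{itemize}
\item[(R5)] Suppose $w_k\in\cS$ converge locally uniformly to $w$, $L_{a_k(z)}w_k\le0$ almost everywhere, and $a_k\to a$ in $L^m$ with $a$ constant. Then $L_aw\le0$ in the viscosity sense, and hence in distributions.
\end{itemize}
Indeed, if $\phi$ is smooth and $L_a\phi\ge0$, then $\cP^-(w_k-\phi)\le C|a_k-a|$ almost everywhere, so $w-\phi$ obeys the maximum principle.

Until Section \ref{s:end} we fix $\ga_0\in(2-\beta_*,2)$. We then fix $\ka\in(0,1)$ and $p\ge2m$ such that
\begin{equation}\label{param}
\ka+D/p<\ga_0,\qquad\text{and, in the elliptic case,}\quad\ka>1-(d-1)\la/\La .
\end{equation}
Any sufficiently large $p$ will do. Note also that $\ga_0>2-D/2$.

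\subsection{Outline of the Method and the Paper}
Section \ref{s:det} contains two deterministic estimates. The second bounds the influence of a single block of the environment, and it accounts for the entries $2$ and $1+(d-1)\la/\La$ in \eqref{beta}. In Section \ref{s:sys} we describe the limits of rescaled equations. Their solutions may be nowhere differentiable, but differences of solutions satisfy a tangent equation at almost every point. In Section \ref{s:rough} we show that if Theorem \ref{main} fails, then there is a limit whose fluctuations are much larger than $r^2$ at small scales $r$.

In Section \ref{s:liou} we rule out such a limit when its tangent equation is supported by a fixed linear one. This is where the exponent $D/2$ appears, and it settles the convex case. Section \ref{s:mono} treats nonconvex operators. We insert a small positive source into the environment in a way that is hard to detect statistically. Far from the source, its effect shifts the Hessian by an amount of order one, and yet it cannot change the tangent equation. That equation is therefore invariant under many translations, which forces it to be linear. The proofs are completed in Section \ref{s:end}.

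\section{Two Estimates for Approximate Solutions}\label{s:det}
We say that $w\in C(\ol U)$ has \emph{defect at most $X$ in $Q$} if some $\wt w\in\cS(Q\cap U)$ satisfies $|w-\wt w|\le X$ in $Q\cap U$. The first lemma is a coarse version of (R4). As in \cite{AS,LS}, it is proved by measuring the set of planes which touch $w$.

\begin{lem}\label{abp}
Let $U$ be admissible, $r\le1$, and let $w\in C(\ol U)$ vanish on $\partial_pU$. Suppose that finitely many cylinders $Q_{r/2}(z_i)$ cover $\ol U$, and that $w$ has defect at most $X_i$ in $Q_r(z_i)$. Then
\[\|w\|_U\le C(d,\la,\La,U)\,r^{-2}\Big(r^D\sum_iX_i^m\Big)^{1/m}.\]
\end{lem}

\begin{proof}
By symmetry it suffices to bound $A:=-\min w$. Since $D\le2m$, we may assume that $A>8\max X_i$. Barriers for the functions $\wt w$ then give $\eta\in(0,\frac14)$, depending only on $d,\la,\La,U$, such that $w>-A/2$ within distance $\eta r$ of $\partial_pU$.

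Say that an affine function $\ell$ \emph{touches at} $z=(x,t)$ if $\ell\le w$ up to time $t$ and $\ell(x)=w(z)\le-A/2$. Divide each $Q_{r/2}(z_i)$ into boundedly many cells of diameter at most $\eta r/4$. Let $\ell,\ell'$ touch at points $z,z'$ of one cell, with $t'\le t$. The function $\wt w-\ell+X_i$ is nonnegative in $Q_{\eta r}(z)$ up to time $t$, and is at most $2X_i$ at $z$. By the Harnack inequality, $w-\ell\le CX_i$ on $B_{\eta r/2}(x)$ at time $t-\eta^2r^2/2<t'$. Hence $\ell'-\ell\le CX_i$ on this ball. Since $(\ell'-\ell)(x')\ge0$, we get $|\ell'-\ell|\le CX_i$ there. So the functions which touch in $Q_{r/2}(z_i)$ form a subset of $\RR^{d+1}$ of measure at most $Cr^{-d}X_i^{d+1}$, and their slopes form a subset of $\RR^d$ of measure at most $Cr^{-d}X_i^d$.

In the parabolic case, each $\ell$ with $-A<\ell<-A/2$ on $\ol B_1$ touches at the first time it meets $w$. In the elliptic case, each slope of length at most $A/4$ belongs to a touching function. In both cases $A^m\le Cr^{-d}\sum X_i^m$. This is the claim, because $d=2m-D$.
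\end{proof}

\begin{lem}\label{block}
There are a dyadic $K_1\ge2$ and a constant $C$, depending on $d,\la,\La,\ka$, with the following property. Let $w\in C(\ol Q_1)$ vanish on $\partial_pQ_1$, and let $z_0\in Q_2$ and $r\le1$. Suppose that $w$ has defect at most $X$ in $Q_{K_1r}(z_0)$, and at most $Y$ in $Q_{r/8}(z)$ for each $z\in\ol Q_1\setminus Q_r(z_0)$. Then
\[\|w\|_{Q_1}\le Cr^{-\ka}X+C_rY,\]
where $C_r$ depends also on $r$.
\end{lem}

\begin{proof}
There is a function $\phi$, with $0\le\phi\le1$ on $Q_1$, such that:
\begin{itemize}
\item $\phi$ is smooth and $\cP^+\phi\le-c_r<0$ in $Q_1\setminus Q_{r/2}(z_0)$;
\item $\phi(y)\ge\phi(z)+cr^\ka$ if $z\in Q_r(z_0)$, $y\in\partial_pQ_{K_1r}(z_0)$ and $y$ is not later than $z$.
\end{itemize}
In the elliptic case take $\phi=\frac13|x-z_0|^\ka$. The first property is then the inequality $\La(1-\ka)<\la(d-1)$ from \eqref{param}. In the parabolic case take $\phi(z_0+rz)=h(\sqrt{1+|x|^2}-bt)$ with $h(s)=1/(1+e^{-s})$. As $|h''|\le h'$, the first property holds for large $b$. The second then holds if $K_1\ge2b+3$.

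Suppose that $A:=\max w>0$, and let $w+\frac A2\phi$ attain its maximum $A'\ge A$ at $z_1=(x_1,t_1)$. Then $w(z_1)\ge A/2$. We consider only times $t\le t_1$.

If $z_1\in Q_r(z_0)$, then $w\le w(z_1)-cAr^\ka$ on the parabolic boundary of $Q_{K_1r}(z_0)\cap Q_1$. The maximum principle for $\wt w$ gives $cAr^\ka\le2X$.

Otherwise, for a small $\delta=\delta(r)>0$, the function
\[\wt w+\tfrac A2\phi-\delta A\,(|x-x_1|^2+t_1-t)\]
is a subsolution of $\cP^-$ in $Q_{r/8}(z_1)\cap Q_1$. It is at least $A'-Y$ at $z_1$, and at most $A'+Y-A\min\{\frac12,\delta r^2/64\}$ on the parabolic boundary. So $A\le C_rY$. The same argument applies to $-w$.
\end{proof}

\section{Systems of Solutions and Their Tangent Equations}\label{s:sys}
\subsection{Systems}
A \emph{system} is a family $T$ of maps $T_Q:C(\ol Q)\to C(\ol Q)$, indexed by the dyadic cylinders, such that
\[T_Qg=g\ \text{ on }\partial_pQ,\qquad T_Qg-T_{Q'}g'\in\cS(Q\cap Q')\]
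for all $Q,Q',g,g'$. By (R1), the solution operators of $v_t+F(D^2v,z)=c$ form a system. By the maximum principle, each $T_Q$ is $1$-Lipschitz and commutes with the addition of affine functions. So $T$ is determined by the countable family
\[\cV:=\{T_Qg:\ Q\text{ dyadic},\ g\text{ a polynomial with rational coefficients}\}.\]
With uniform convergence of each member of $\cV$, the systems form a Polish space.

A \emph{solution} of $T$ in an open set $U$ is a continuous $v$ with $v=T_Qv$ in $Q$ whenever $\ol Q\subseteq U$. Each $T_Qg$ is a solution in $Q$, and differences of solutions belong to $\cS$. Set
\[v_Q:=T_Q0,\qquad X(Q):=\|v_Q\|_Q .\]
Every solution has defect at most $X(Q)$ in $Q$. The maximum principle gives
\begin{equation}\label{basic}
\|T_Qg-g\|_Q\le X(Q)+2[g]_Q,\qquad X(Q)\le2[T_Qg]_Q .
\end{equation}
If $Q$ has radius $R\ge r$ and $\ol Q$ is covered by dyadic cylinders $Q_{r/2}(z_i)$, then Lemma \ref{abp} gives
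\begin{equation}\label{avg}
R^{-2}X(Q)\le C\Big((r/R)^D\sum_i\big(r^{-2}X(Q_r(z_i))\big)^m\Big)^{1/m}.
\end{equation}
For dyadic $z,r$ and $s>0$, the \emph{rescaling of $T$ by $(z,r,s)$} is the system whose solutions are $s^{-1}v(z+r\,\cdot)$, with $v$ a solution of $T$.

For a random system we put $s(r):=\|X(Q_r)\|_p$. It has \emph{range} $\rho$ if $(T_Q)_{Q\subseteq U}$ and $(T_Q)_{Q\subseteq U'}$ are independent whenever $\operatorname{dist}(U,U')>\rho$. A \emph{zero-range system} is a random system of range $0$ whose law is invariant under dyadic translations.

\begin{lem}\label{cpt}
Let $T^n$ be random systems whose ranges tend to $0$, such that each dyadic translation preserves the law of $T^n$ for large $n$. Suppose that $\ga>\ga_0$ and $\limsup_ns_n(r)\le Cr^\ga$ for all dyadic $r\le1$. Then:
\begin{enumerate}
\item a subsequence converges in law to a zero-range system;
\item $\lim_{K\to\infty}\limsup_n\EE[X_n(Q)^p;\,X_n(Q)>K]=0$ for each $Q$;
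\item random solutions $u_n$ of $T^n$ in $Q_{2L}$, with $\|u_n\|_{Q_{2L}}$ bounded in probability, are tight in $C(\ol Q_L)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $Q$. By \eqref{avg}, $\limsup_n\|X_n(Q)\|_p<\infty$. For small $r$, cover $\ol Q$ by $O(r^{-D})$ dyadic cylinders $Q_{r/4}(z_i)$, and put $X_i:=X_n(Q_r(z_i))$. Then
\[\limsup_n\|\max_iX_i\|_p\le Cr^{\ga-D/p}.\]
In $Q_r(z_i)\cap Q$, the function $T^n_Qg$ is within $X_i$ of a member of $\cS$. That member is bounded by $\|g\|_Q+X_n(Q)+X_i$, and is within $X_i$ of $g$ on $\partial_pQ$. By (R2), the modulus of continuity of $T_Q^ng$ at distance $\delta$ is at most $C\max X_i$, plus a term which tends to zero in probability as $\delta\to0$, uniformly for large $n$. Since $r$ is arbitrary, $T^n_Qg$ is tight. Independence and invariance pass to limits in law, so (1) follows. The same argument gives (3).

For (2), let $z_0$ be a point $z_i$ at which $X_i$ is largest. If $z\in\ol Q\setminus Q_{4r}(z_0)$, then $Q_{r/2}(z)\subseteq Q_r(z_i)$ for some $i$ with $|z_i-z_0|\ge3r$. Lemma \ref{block}, rescaled to $Q$ and with radius $4r$, yields
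\[X_n(Q)\le Cr^{-\ka}\max_iX_n(Q_{4K_1r}(z_i))+C_r\max_{|z_i-z_l|\ge3r}\min\{X_i,X_l\}.\]
For large $n$ the first term has $L^p$ norm at most $Cr^{\ga-\ka-D/p}$, which is small by \eqref{param}. The second is bounded in $L^{2p}$ as $n\to\infty$, since independence gives $\EE\min\{X_i,X_l\}^{2p}\le\EE X_i^p\,\EE X_l^p$.
\end{proof}

\subsection{Tangent Equations}
Fix a system and a function $u\in C(Q_1)$ such that $v-u\in\cS_K$, where defined, for every $v\in\cV$. For instance, $u$ may be a solution. At almost every $z\in Q_1$, the jet $J(v-u)(z)$ exists for each $v=T_Qg\in\cV$ with $z\in Q$. Let $\cJ_z$ be the set of these jets, and $\cJ_z^\rho$ the subset arising from cylinders of radius at most $\rho$. Define
\[\Phi^+_z(j):=\inf_{j'\in\cJ_z}\cP^+(j-j'),\qquad\Phi^-_z(j):=\sup_{j'\in\cJ_z}\cP^-(j-j').\]
Since $\cJ_z-\cJ_z\subseteq\cC$, we have $\Phi_z^-\le\Phi_z^+$. Both functions are therefore finite and vanish on $\cJ_z$. They satisfy
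\begin{equation}\label{ell}
\cP^-(j-j')\le\Phi^\pm_z(j)-\Phi^\pm_z(j')\le\cP^+(j-j').
\end{equation}

\begin{lem}\label{tan}
For almost every $z\in Q_1$, the functions $\Phi_z^+$ and $\Phi_z^-$ have the same sign, in $\{-1,0,1\}$, at every jet. This sign is unchanged if $\cJ_z$ is replaced by any $\cJ_z^\rho$.
\end{lem}

\begin{proof}
Passing to $\cJ^\rho_z$ raises $\Phi^+_z$ and lowers $\Phi^-_z$. So it suffices to prove the first assertion for the functions built from $\cJ_z^\rho$, with $\rho$ dyadic. By \eqref{ell}, both increase strictly from $-\infty$ to $\infty$ along each line with direction $(-I,0)$. If their signs differ anywhere, then $\Phi_z^-<0<\Phi_z^+$ on an open set. If the lemma fails, there are thus a jet $j$ and $\delta>0$ for which
\[E:=\{z:\Phi_z^-(j)<-\delta,\ \Phi_z^+(j)>\delta\}\]
has positive measure.

Given $\eta>0$, choose a dyadic $Q\Subset Q_1$ of radius $r\le\rho$ with $|Q\setminus E|\le\eta|Q|$. Choose a rational polynomial $g$ within $\eta r^2$ of $u+q_j$ on $\ol Q$, and set $w:=T_Qg-u-q_j\in\cS_{K+C|j|}(Q)$. Almost everywhere $Jw(z)+j\in\cJ^\rho_z$. Hence $\cP^+w>\delta$ and $\cP^-w<-\delta$ almost everywhere in $E\cap Q$. Apply (R4) to the sum of $\pm w$ and a nonnegative smooth bump of height $c\delta r^2$. At the center of $Q$ we obtain, for both signs,
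\[\pm w\le(\eta+C\eta^{1/m}-c\delta)\,r^2 .\]
This is impossible for small $\eta$.
\end{proof}

We call the common zero set $Z_z$ the \emph{tangent equation} at $z$. Equivalently,
\begin{equation}\label{Z}
Z_z=\{j:\ j-\cJ_z\subseteq\cC\}.
\end{equation}
Changing $u$ only translates $Z_z$. By Lemma \ref{tan}, $Z_z$ is determined up to translation by the maps $T_Q$ with $Q$ in any neighborhood of $z$. For such local objects there is a zero--one law.

\begin{lem}\label{01}
Let $T$ be a zero-range system, and let $\theta(z,T)$, $z\in Q_1$, be bounded and measurable. Suppose that for each $\rho>0$ it agrees almost everywhere with a function of $z$ and $(T_Q)_{Q\subseteq Q_\rho(z)}$ which is invariant under simultaneous dyadic translation of $z$ and $T$. Then $\theta$ is almost everywhere equal to a constant.
\end{lem}

\begin{proof}
For almost every pair $z,z'$, the variables $\theta(z,T)$ and $\theta(z',T)$ are independent. Hence $\int_Q(\theta-\EE\theta)\,dz$ has variance zero for each dyadic $Q\subseteq Q_1$, and $\theta=\EE\theta$ almost everywhere. The function $\EE\theta$ is measurable and invariant under a dense set of translations, so it is constant.
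\end{proof}

\section{The Critical Exponent and Rough Systems}\label{s:rough}
Let $\mathscr L$ be any class of laws satisfying (F1)--(F4) with the same $d,\la,\La,R_0$. Fix a dyadic $r_0=r_0(d)\ge1$ such that the cylinders $Q_{r_0/4}(k)$, $k\in\ZZ^m$, cover $\RR^m$. From now on all radii are dyadic.

For a law in $\mathscr L$, let $v_{R,c}$ solve $v_t+F(D^2v,z)=c$ in $Q_R$ with zero boundary values, and let $X_{R,c}$ be its supremum norm. By (R1),
\begin{equation}\label{cdep}
C^{-1}R^2|c-c'|\le\|v_{R,c}-v_{R,c'}\|_{Q_R}\le CR^2|c-c'| .
\end{equation}
The function $v_{R,c}$ increases with $c$. It is nonpositive for $c=-K_0$ and nonnegative for $c=K_0$. So there is $c_R\in[-K_0,K_0]$ with
\[\|\max v_{R,c_R}\|_p=\|\min v_{R,c_R}\|_p=:\sigma(R).\]
Then $\|X_{R,c_R}\|_p\le2\sigma(R)$, and $\sigma(R)\le\|X_{R,c}\|_p$ for every $c$. For $r_0\le r\le R$, \eqref{avg} gives $\|X_{R,c_r}\|_p\le C(R/r)^2\sigma(r)$. Together with \eqref{cdep}, this yields
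\begin{equation}\label{sig}
\sigma(R)\le C(R/r)^2\sigma(r),\qquad|c_R-c_r|\le Cr^{-2}\sigma(r),\qquad\sigma(r)\le\|X_{r,c_R}\|_p\le C\sigma(r).
\end{equation}
Let $\ga^*\le2$ be the infimum of those $\ga$ for which there is a constant $C$ such that
\begin{equation}\label{gstar}
\sigma(R)\le C(R/r)^\ga\sigma(r)\qquad\text{for all laws in $\mathscr L$ and all }r_0\le r\le R .
\end{equation}
Our aim is to prove that $\ga^*\le\ga_0$.

Call a zero-range system \emph{rough} if $s(1)>0$ and there are $\ga_0<\ga\le\ga'<2$ and $C$ such that
\begin{equation}\label{rough}
s(r)\le Cr^\ga,\qquad s(R)\le C(R/r)^{\ga'}s(r)\qquad\text{for }r\le R\le1 .
\end{equation}
In particular, $s(r)/r^2\to\infty$ as $r\to0$.

\begin{prop}\label{exist}
If $\ga^*>\ga_0$, then $\ga^*<2$, and some rough system is a limit in law of rescalings of equations $v_t+F(D^2v,z)=c$ with laws in $\mathscr L$, at radii tending to infinity.
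\end{prop}

\begin{proof}
Let $\ga_n<\ga^*$ tend to $\ga^*$. There are laws in $\mathscr L$ and radii $r_n\le R_n$ such that $\sigma(R_n)>n(R_n/r_n)^{\ga_n}\sigma(r_n)$. We may assume that $R_n$ maximizes $\sigma(R)R^{-\ga_n}$ over $[r_n,R_n]$. By \eqref{sig}, $R_n/r_n\to\infty$. Rescale the equation with $c=c_{R_n}$ by $(0,R_n,\sigma(R_n))$. By \eqref{sig}, Lemma \ref{cpt} applies. A subsequence converges to a zero-range system which satisfies \eqref{rough} with $\ga=\ga^*$ and any $\ga'>\ga^*$, and for which
\begin{equation}\label{bal}
\|\max v_{Q_1}\|_p=\|\min v_{Q_1}\|_p=1 .
\end{equation}
It remains to exclude $\ga^*=2$.

In that case, let $r\to0$ in \eqref{avg}, using coverings by regular grids. The average on the right has bounded mean. Its variance tends to zero, because $p\ge2m$ and each term is independent of all but boundedly many others. Hence, almost surely, $X(Q)\le C_0R^2$ for every dyadic cylinder $Q$ of radius $R$, with $C_0$ deterministic.

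It follows that all solutions belong to $\cS_{CC_0}$. Indeed, let a smooth $\phi$ touch a solution $v$ from above at $z$, with $\cP^-\phi>K>0$ near $z$. Take a small dyadic $Q=Q_R(z')$ with $|z-z'|\le R/2$. Then $\cP^-(v-v_Q-\phi)\le-K$ in $Q$, and this function is nonpositive on $\partial_pQ$. Its value at $z$ is therefore at most $-cKR^2$. That value is $-v_Q(z)$, so $K\le CC_0$. The other inequality is symmetric.

We may thus use Lemma \ref{tan} with $u=0$. By Lemma \ref{01}, the sign of $\Phi_z^+(0)$ is a deterministic constant. If $\Phi_z^+(0)\ge0$, then by \eqref{ell}, for almost every $z$,
\[\cP^-v_{Q_1}(z)\le\Phi^+_z(Jv_{Q_1}(z))-\Phi^+_z(0)\le0 .\]
So $v_{Q_1}\le0$ almost surely, by (R4). If $\Phi_z^+(0)\le0$, then likewise $v_{Q_1}\ge0$. Both contradict \eqref{bal}.
\end{proof}

The inequality $\ga^*<2$ used none of (H1)--(H3). It is the algebraic rate of \cite{AS,LS} for the correctors.

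For the rest of this section, $T$ is a rough system, $u:=v_{Q_1}$, and $z$ is uniformly distributed in $Q_{1/2}$ and independent of $T$.

\begin{lem}\label{back}
For $\rho\le\frac1{16}$ we have $\EE\big[[u]_{Q_\rho(z)}^\nu\big]\le Cs(\rho)^\nu$.
\end{lem}

\begin{proof}
Let $Q^1:=Q_1$. For $r\le\frac12$, partition $Q_{1/2}$ into $O(r^{-D})$ cells of diameter at most $r/8$, in such a way that the partitions are nested. Let $Q^r$ be a dyadic cylinder of radius $r$, depending only on the cell of $z$, whose center is within $r/4$ of $z$. Then
\[[u]_{Q_\rho(z)}\le X(Q^{8\rho})+\sum_{8\rho\le r\le1/2}[v_{Q^{2r}}-v_{Q^r}]_{Q_\rho(z)} .\]
Each difference belongs to $\cS(Q_{r/2}(z'))$ for every $z'$ in the cell. We apply (R3) cell by cell and take expectations. By \eqref{rough}, the $\nu$-th moment of the term with index $r$ is at most
\[C\big((\rho/r)^2(s(r)+s(2r))\big)^\nu\le C(\rho/r)^{(2-\ga')\nu}s(\rho)^\nu .\]
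Since $\nu\le1$ and $\ga'<2$, these bounds can be summed.
\end{proof}

\begin{lem}\label{blow}
There are $r_k\to0$ such that, with $s_k:=s(r_k)$, the rescalings of $T$ by $(0,r_k,s_k)$ satisfy the hypotheses of Lemma \ref{cpt} and converge in law to a rough system $T'$. In particular, it is not true that almost surely $X(Q_r)=O(r^2)$ as $r\to0$.
\end{lem}

\begin{proof}
Fix $\ga_1\in(\ga_0,\ga)$. The numbers $s(r)r^{-\ga_1}$ are positive and tend to zero. So there are $r_k\to0$ which maximize them over $r\le r_k$. Lemma \ref{cpt} applies with exponent $\ga_1$. The limit of a subsequence has $s'(1)=1$ and satisfies \eqref{rough} with $\ga_1$ and $\ga'$. If $X(Q_r)=O(r^2)$ almost surely, then $X(Q_{r_k})/s_k\to0$ almost surely, contradicting $s'(1)=1$.
\end{proof}

The following notation is used in the next two sections. Let $z_k$ be a dyadic point with $|z_k-z|\le r_k$, chosen as a function of $z$ with finitely many values. Let $T^k$ be the rescaling of $T$ by $(z_k,r_k,s_k)$. Its conditional law given $z$ does not depend on $z$. Given a dyadic $L\ge1$, let $u^k$ be the function $s_k^{-1}u(z_k+r_k\,\cdot)$ minus a best affine approximation on $Q_{2L}$. It is a solution of $T^k$. By Lemma \ref{back}, \eqref{rough} and Lemma \ref{cpt}(3), for large $k$,
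\begin{equation}\label{uk}
\EE\big[\|u^k\|_{Q_{2L}}^\nu\big]\le CL^{\ga'\nu},\qquad\text{and }(u^k)\text{ is tight in }C(\ol Q_L).
\end{equation}

\section{A Liouville Theorem, and the Convex Case}\label{s:liou}
\begin{prop}\label{liou}
Let $T$ be a rough system and let $\la I\le a\le\La I$ be deterministic. On no extension of the probability space is there a random solution $u\in C(\ol Q_1)$ of $T$ such that, almost surely,
\[L_a(T_Qg-u)\le0\ \text{ in distributions, for all }T_Qg\in\cV\text{ with }Q\subseteq Q_1 .\]
\end{prop}

\begin{proof}
Suppose that $u$ exists, and let $\zeta$ be the distribution $L_au$. Let $Q\subseteq Q_1$ be dyadic and $0\le\psi\in C_c^\infty(Q)$. Since $u$ is a uniform limit of functions $T_Qg\in\cV$,
\begin{equation}\label{local}
\zeta(\psi)=\sup_g\int T_Qg\;L_a^*\psi .
\end{equation}
The right side depends only on $T_Q$. Thus $\zeta$ is stationary, and its values on separated dyadic cylinders are independent. This use of a local maximum is reminiscent of the energy quantities of \cite{AKM}. We show that $\zeta$ is deterministic.

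Apply Lemma \ref{back} to $v_{Q_1}$ and (R3) to $u-v_{Q_1}$. We find a constant $K$ and, for each $\rho\le\frac1{16}$, a deterministic point $z_\rho\in Q_{1/2}$ such that
\[\PP\big[[u]_{Q_\rho(z_\rho)}\le K\rho^\ga\big]\ge\tfrac12 .\]
Fix $0\le\varphi\in C^\infty_c(Q_1)$. For small $r$, a partition of unity gives $\varphi=\sum_i\psi_i$ with $O(r^{-D})$ terms. Here $\psi_i\ge0$, $|L_a^*\psi_i|\le Cr^{-2}$, and $\psi_i$ is supported in a dyadic cylinder of radius $r$ which is separated from all but boundedly many of the others.

If $\rho/r$ is large, then $Q_\rho(z_\rho)$ contains $c(\rho/r)^D$ separated dyadic translates of this cylinder. The values of $\zeta$ on the corresponding translates of $\psi_i$ are independent copies of $\zeta(\psi_i)$. With probability at least $\frac12$, all of them are bounded by $C_1r^{D-2}\rho^\ga$. Therefore
\begin{equation}\label{tail}
\PP\big[|\zeta(\psi_i)|>C_1r^{D-2}\rho^\ga\big]\le C(r/\rho)^D\qquad\text{for }r\le\rho\le\tfrac1{16}.
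\end{equation}

Fix $\rho_0\le\frac1{16}$, and let $\Sigma_r$ be the sum of those $\zeta(\psi_i)$ whose modulus is at most $C_1r^{D-2}\rho_0^\ga$. Since $u$ is uniformly continuous, $\max_i|\zeta(\psi_i)|=o(r^{D-2})$. So almost surely $\Sigma_r=\zeta(\varphi)$ for all small $r$. By \eqref{tail}, independence and $D\ge2$,
\[\operatorname{Var}\Sigma_r\le Cr^{-D}\sum_{r\le\rho\le\rho_0}r^{2D-4}\rho^{2\ga}(r/\rho)^D\le C\sum_{\rho\le\rho_0}\rho^{2\ga+D-4}\le C\rho_0^{2\ga+D-4}.\]
The exponent is positive because $\ga>2-D/2$. Letting $r\to0$ and then $\rho_0\to0$, we see that $\zeta(\varphi)$ is deterministic.

A deterministic stationary distribution is a constant, so $u$ is smooth in $Q_1$. By \eqref{basic}, $X(Q_r)\le2[u]_{Q_r}=O(r^2)$ almost surely. This contradicts Lemma \ref{blow}.
\end{proof}

\begin{prop}\label{convex}
If the laws in $\mathscr L$ satisfy (H1), then $\ga^*\le\ga_0$.
\end{prop}

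\begin{proof}
Replacing $F(M,z)$ by $-F(-M,z)$ if necessary, we may assume that the operators are convex. A convex combination of solutions is then a subsolution. For smooth $F$ this holds because solutions are classical, by the Evans--Krylov theorem, and the general case follows by mollifying $F$.

Suppose that $\ga^*>\ga_0$. Let $T$ be the rough system of Proposition \ref{exist}, and $u=v_{Q_1}$. Passing to the limit in (R1), we have $\cP^-(v-u)\le0$ for each convex combination $v$ of members of $\cV$, on their common domain. So $\cP^-\le0$ on the convex hull of $\cJ_y$, for almost every $y\in Q_1$. By the minimax theorem, the compact convex set of matrices $\la I\le a\le\La I$ with $L_a\le0$ on $\cJ_y$ is nonempty. Let $a(y)$ be its element of least Euclidean norm, which is measurable in $(y,T)$. Then
\begin{equation}\label{supp}
L_{a(y)}(v-u)(y)\le0\qquad\text{for almost every }y
\end{equation}
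and every $v\in\cV$. By (R3), uniform convergence of solutions implies local convergence in measure of these jets. So \eqref{supp} holds for every solution $v$.

We now blow up at the random point $z$, with $L=1$. By \eqref{uk}, a subsequence of $(T^k,u^k,a(z))$ converges in law to a triple $(T',u',a')$, where $T'$ is rough and $u'\in C(\ol Q_1)$ is a solution of $T'$. Almost surely $z$ is a Lebesgue point of $a$, so $a(z_k+r_k\,\cdot)\to a(z)$ in $L^m(Q_1)$. By Skorokhod's representation, \eqref{supp} and (R5),
\[L_{a'}(T'_Qg-u')\le0\qquad\text{for all dyadic }Q\subseteq Q_1\text{ and all rational polynomials }g .\]

We claim that $a'$ is independent of $T'$. Let $f$ be a bounded continuous function of a system which involves finitely many cylinders. Regard $f_k:=f(T^k)-\EE f(T^k)$ as a function of $(z,T)$. Its values at two points more than $Cr_k$ apart are independent, so $\int_Ef_k\,dz\to0$ in $L^2(\PP)$ for each measurable $E\subseteq Q_{1/2}$. Hence $f_k\to0$ weakly in $L^2(dz\otimes\PP)$. Testing with bounded continuous functions of $a(z)$ proves the claim.

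After conditioning on $a'$, the system $T'$ is therefore still rough. This contradicts Proposition \ref{liou}.
\end{proof}

\section{Linearity of the Tangent Equation Without Convexity}\label{s:mono}
In this section the laws in $\mathscr L$ all satisfy (H2), or all satisfy (H3) with the same $\pi_0$. We suppose that $\ga^*>\ga_0$ and let $T$ be the rough system of Proposition \ref{exist}. The hypotheses enter only through the following coupling.

\begin{lem}\label{couple}
Let $Q^1,\dots,Q^N\subseteq Q$ be dyadic cylinders and $E_i\subseteq Q^i$ compact sets. Suppose that $\PP[v_{Q^i}>h\text{ on }E_i]>\pi>0$ for each $i$. Then $T$ can be coupled with a random system $\wt T$ such that:
\begin{enumerate}
\item the relative entropy of the law of $\wt T$ with respect to that of $T$ is bounded in terms of $N$, $\pi$ and, under (H3), $\pi_0$;
\item $\wt T_{Q^i}0\ge h$ on $E_i$ for every $i$;
\item if $\wt v$ and $v$ are solutions of $\wt T$ and $T$, then $\cP^+(\wt v-v)\ge0$, and $\wt v-v\in\cS$ outside $\ol Q$.
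\end{enumerate}
\end{lem}

\begin{proof}
Consider the rescaled equations which converge to $T$. Far enough along the sequence, the corresponding events $\cE_i$ have probability greater than $\pi$. By comparison, they are decreasing in $F$. We construct an operator $\wt F\le F$ which lies in every $\cE_i$, has bounded relative entropy, and equals $F$ at distance greater than $R_0$ from the unscaled copy of $Q$. The lemma then follows by passing to the limit. Indeed, the entropy bound gives tightness and is lower semicontinuous, while (2) and (3) are closed conditions.

Under (H2), the event $\cE:=\bigcap\cE_i$ has probability at least $\pi^N$, and $\PP[\,\cdot\,|\cE]$ is stochastically dominated by $\PP$. Strassen's theorem \cite{St} gives $\wt F\le F$ with law $\PP[\,\cdot\,|\cE]$. Away from $Q$ the two operators have the same law by (F1). Being ordered, they coincide there.

Under (H3) we use the sequential coupling of Marton \cite{Ma}. Let $\mu$ be the law of $\xi_0$. We construct $\xi$ with the product law, and $\xi^i$ with that law conditioned on $\cE_i$. We proceed one site at a time through the finitely many sites on which the events depend; at the other sites all configurations agree. Given the previous sites, let $q_i$ be the required conditional density of $\xi^i_k$ with respect to $\mu$. Draw $\xi_k$ from $\mu$. Accept it as $\xi_k^i$ with probability $\min\{1,q_i(\xi_k)\}$, and otherwise draw $\xi^i_k$ from the normalization of $(q_i-1)_+\mu$. Put $\wt\xi_k:=\xi_k$ if it was accepted for all $i$, and $\wt\xi_k:=\xi^-$ otherwise. Then $\wt\xi$ arises from $\xi$, and from each $\xi^i$, by changing some coordinates to $\xi^-$. So $\wt F\le F$ and $\wt F\in\bigcap\cE_i$.

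Given $\xi_k$, the probability of a rejection is $b(\xi_k)$, where $b\le\sum_i(1-q_i)_+$. The conditional density of $\wt\xi_k$ is
\[\wt q=1-b+\mathbf 1_{\{\xi^-\}}\,\mu(\{\xi^-\})^{-1}\int b\,d\mu .\]
Using $(1-q)_+^2\le2(q\log q-q+1)$, we obtain
\[\int\wt q\log\wt q\,d\mu\le\int(\wt q-1)^2d\mu\le\frac4{\pi_0}\int b^2d\mu\le\frac{8N}{\pi_0}\sum_i\int q_i\log q_i\,d\mu .\]
By the chain rule and convexity, the relative entropy of $\wt\xi$ is at most $8N^2\pi_0^{-1}\log(1/\pi)$.
\end{proof}

\begin{prop}\label{linear}
Let $u=v_{Q_1}$, and let $z$ be uniform in $Q_{1/2}$ and independent of $T$. With probability at least $\frac12$, we have $Z_z=\ker L_a$ for some $\la I\le a\le\La I$.
\end{prop}

\begin{proof}
\emph{Step 1. Inserting a source.} The system $T'$ of Lemma \ref{blow} has $T'_{Q_1}0\ne0$ with positive probability. The hypotheses are invariant under $F(M,z)\mapsto-F(-M,z)$, so we may assume that this function takes positive values with positive probability. Then there are $h,\pi>0$ and $\ol Q_\delta(y_0)\subseteq Q_1$ such that, for large $k$,
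\[\PP\big[T^k_{Q_1}0>h\text{ on }\ol Q_\delta(y_0)\big]>\pi .\]
Let $\eta:=h/256$. By \eqref{uk} and $\ga'<2$, we can fix a dyadic $L\ge8$ such that $\|u^k\|_{Q_L}\le\eta L^2$ with probability at least $\frac34$, for large $k$. Fix a finite set $\mathcal Y\subseteq Q_{L-1}$ of dyadic points such that the cylinders $Q_{\delta/2}(y)$, $y\in\mathcal Y$, cover $Q_{L-1}$.

Conditionally on $z$, Lemma \ref{couple} gives a system $\wt T_k$ which differs from $T$ only in $\ol Q_{Lr_k}(z_k)$, in the sense of (3), and whose rescaling $\wt T^k$ by $(z_k,r_k,s_k)$ satisfies
\begin{equation}\label{plant}
\wt T^k_{Q_1(y)}0\ge h\ \text{ on }\ol Q_\delta(y+y_0)\qquad\text{for every }y\in\mathcal Y .
\end{equation}
We realize all the $\wt T_k$ on one probability space together with $(z,T)$. The relative entropy $H$ is bounded independently of $k$. The inequality $\wt\PP[B]\log(1/\PP[B])\le H+\log2$ therefore gives
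\begin{equation}\label{contig}
\sup_k\PP[(z,\wt T_k)\in B]\to0\qquad\text{as }\PP[(z,T)\in B]\to0 .
\end{equation}
For $v=T_Qg\in\cV$ write $\wt v_k:=(\wt T_k)_Qg$, and let $w_k:=\wt u_k-u$. This function vanishes on $\partial_pQ_1$ and satisfies $\cP^+w_k\ge0$, so it is nonnegative. It belongs to $\cS$ outside $\ol Q_{Lr_k}(z_k)$.

We claim that there are $\delta'>0$ and events $\mathcal G_k$ of probability at least $\frac12$ on which
\begin{equation}\label{gap}
w_k\ge\min_{\ol Q_{Lr_k}(z_k)}w_k+\tfrac12hs_k
\end{equation}
in the earlier half of a cylinder of radius $\delta'r_k$ centered in $\ol Q_{Lr_k/2}(z_k)$. In the elliptic case this means a whole ball.

We work in the rescaled variables. Suppose that $\|u^k\|_{Q_L}\le\eta L^2$, and let $z_1=(x_1,t_1)$ minimize $u^k+8\eta(|x|^2-t)$ over $\ol Q_L\cap\{t\le0\}$. Then $|z_1|\le L/2$. With $\ell(x):=u^k(z_1)-16\eta\,x_1\cdot(x-x_1)$, we have
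\[u^k\ge\ell-8\eta(|x-x_1|^2+t_1-t)\ge\ell-h/4\qquad\text{in }\ol Q_2(z_1)\cap\{t\le t_1\}.\]
Choose $y\in\mathcal Y$ with $|y+y_0-z_1|<\delta/2$, so that $Q_1(y)\subseteq Q_2(z_1)$. Let $\wt v$ be any solution of $\wt T^k$ with $\wt v\ge u^k$ in $Q_L$. The maximum principle in $Q_1(y)\cap\{t\le t_1\}$ and \eqref{plant} give $\wt v\ge\ell+3h/4$ in $Q_{\delta/2}(z_1)\cap\{t\le t_1\}$. By the tightness in \eqref{uk}, there is $\delta'\le\delta/2$ such that $u^k\le\ell+h/4$ in $Q_{\delta'}(z_1)$, outside a further event of probability $\frac14$. Taking for $\wt v$ the rescaling of $\wt u_k-\min_{\ol Q_{Lr_k}(z_k)}w_k$, with the same affine correction as $u^k$, we obtain \eqref{gap}.

\smallskip
\emph{Step 2. The source is invisible at unit scale.} Let $v=T_Qg\in\cV$, and work on the event $z\in Q$. Let $Q':=Q_{2K_1Lr_k}(z_k)$. Since $\wt v_k-(\wt T_k)_{Q'}v\in\cS(Q')$, \eqref{basic} shows that $\wt v_k-v$ has defect at most $\wt X_k(Q')+2[v]_{Q'}$ in $Q'$. The first term is $O(s_k)$ in probability by \eqref{contig}. So is the second, by Lemma \ref{back} and because $[v-u]_{Q'}=O(r_k^2)$. Lemma \ref{block}, with radius $2Lr_k$ and $Y=0$, gives
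\begin{equation}\label{small}
\|\wt v_k-v\|_Q=O(r_k^{\ga-\ka})\qquad\text{in probability}.
\end{equation}

Let $j_v$ be the jet of $v-u$ at $z$. Let $e_v(\rho)$ be the supremum over $0<|y|\le\rho$ of the absolute remainder in its expansion at $z+y$, divided by $|y|^2$. Define $\wt j_{v,k}$ and $\wt e_{v,k}$ in the same way from $\wt v_k-\wt u_k$. These are the same measurable functions, evaluated at $(z,\wt T_k)$ in place of $(z,T)$. Almost surely $e_v(\rho)\to0$ as $\rho\to0$. By \eqref{contig}, $\wt e_{v,k}(\rho)\to0$ in probability, uniformly in $k$. For small $\rho$,
\[|\wt j_{v,k}-j_v|\le C\big(e_v(\rho)+\wt e_{v,k}(\rho)+\rho^{-2}\|\wt v_k-v\|_Q+\rho^{-2}\|w_k\|_{Q_1}\big),\]
so $\wt j_{v,k}\to j_v$ in probability. Put $\ol\rho_k:=r_k^{(\ga-\ka)/4}$. Along a subsequence we have, almost surely and for all $v\in\cV$ defined near $z$,
\begin{equation}\label{as}
\wt j_{v,k}\to j_v,\qquad\wt e_{v,k}(\ol\rho_k)\to0,\qquad\ol\rho_k^{\,-2}\|w_k\|_{Q_1}\to0 .
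\end{equation}
With probability at least $\frac12$, infinitely many of the events $\mathcal G_k$ occur along this subsequence. We fix such an outcome and keep only those $k$. The rest of the proof is deterministic.

\smallskip
\emph{Step 3. The far field.} For $2Lr_k\le\rho\le\frac1{16}$, let
\[\ol w(\rho):=\max_{\ol Q_1\setminus Q_\rho(z_k)}w_k,\qquad\ul w(\rho):=\min_{\ol Q_\rho(z_k)}w_k,\]
and put $\omega(\rho):=\ol w(\rho)-\ul w(2\rho)$. Both extrema are attained on $\{|y-z_k|=\rho\}$. So $\omega(\rho)$ is the oscillation of $w_k$ on the annulus $A_\rho:=\{\rho\le|y-z_k|\le2\rho\}$. We claim that
\begin{equation}\label{doub}
C^{-1}\omega(\rho)\le\omega(2\rho)\le C\omega(\rho)\qquad\text{for }2Lr_k\le\rho\le\tfrac1{64}.
\end{equation}
In the elliptic case, the first inequality is the Harnack inequality for $w_k-\ul w(4\rho)$ on $A_\rho$. The second is the Harnack inequality for $\ol w(\rho)-w_k$ on $A_{2\rho}$. In the parabolic case, $w_k$ vanishes before the initial time of $Q_{Lr_k}(z_k)$. So $\ul w=0$, and $\omega=\ol w$ is nonincreasing. Each point on the side or top of $Q_\rho(z_k)$ is joined to $z_k+(0,4\rho^2)$ by a forward Harnack chain of bounded length which avoids $\ol Q_{\rho/2}(z_k)$. This gives the first inequality.

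By \eqref{gap} and the weak Harnack inequality for $w_k-\ul w(4Lr_k)$, we have $\omega(2Lr_k)\ge cs_k$ with $c$ independent of $k$. Let $\rho_k$ be the least dyadic $\rho\ge2Lr_k$ with $\omega(\rho)\le\rho^2$. Recall that $s_k/r_k^2\to\infty$. From \eqref{as} and \eqref{doub} we get
\[\rho_k/r_k\to\infty,\qquad\rho_k/\ol\rho_k\to0,\qquad c\rho_k^2\le\omega(\rho_k)\le\rho_k^2 .\]
By \eqref{doub} and (R2), a subsequence of $\rho_k^{-2}\big(w_k(z_k+\rho_k\,\cdot)-\ul w(2\rho_k)\big)$ converges locally uniformly to a nonconstant function $W\in\cS(\RR^m\setminus\{0\})$. It satisfies $W\ge0$ in $Q_2\setminus\{0\}$ and $W\le1$ outside $Q_1$. In the parabolic case, $W\ge0$ everywhere and $W=0$ for $t<0$.

\smallskip
\emph{Step 4. The jets of $W$ are periods of $Z_z$.} Let $v,v'\in\cV$ be defined near $z$. Outside $\ol Q_{Lr_k}(z_k)$, the function
\[\wt v_k-v'=(\wt v_k-\wt u_k)+w_k-(v'-u)\]
belongs to $\cS$. We rescale it by $\rho_k$, subtract affine functions and use \eqref{as}. This shows that $W+q_{j_v}-q_{j_{v'}}\in\cS(\RR^m\setminus\{0\})$.

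Let $j_0$ be the jet of $W$ at some point. Then $j_0+\cJ_z-\cJ_z\subseteq\cC$, so $j_0+\cJ_z\subseteq Z_z$ by \eqref{Z}. Thus $\Phi^+_z$ vanishes on $j_0+\cJ_z$, and \eqref{ell} gives
\[\Phi_z^-(j-j_0)\le\Phi_z^+(j)\le\Phi_z^+(j-j_0)\qquad\text{for all }j .\]
By Lemma \ref{tan} the outer terms have the same sign. So $j_0$ belongs to the closed group $G:=\{j:Z_z+j=Z_z\}$.

\smallskip
\emph{Step 5. Conclusion.} Since $0\in\cJ_z$, we have $G\subseteq Z_z\subseteq\cC$. As $\cC$ is a closed cone, it contains the rational combinations of elements of $G$, and hence the linear span of $G$. So $\cP^+\ge0$ on this span. By the Hahn--Banach theorem, some linear functional below $\cP^+$ vanishes on $G$. Every such functional has the form $L_a$ with $\la I\le a\le\La I$.

Therefore $L_aW=0$ almost everywhere, and by (R5) classically, in $\RR^m\setminus\{0\}$. By the bounds in Step 3, $W$ is a constant plus a positive multiple of the fundamental solution of $L_a$. This follows from the theorems of B\^ocher and Liouville in the elliptic case, and from Widder's representation theorem in the parabolic case.

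By homogeneity, the jets of $W$ form a union of rays, so $G$ contains their linear span. This span is $\ker L_a$. To see this, change variables so that $a=I$. In the elliptic case the Hessians are nonzero multiples of $d\,x\otimes x-|x|^2I$, and these span the traceless matrices. In the parabolic case, for $t>0$, they are nonzero multiples of $x\otimes x-2tI$, and these span $\mathbb S^d$. Thus $Z_z$ is a union of translates of $\ker L_a$. It meets the line $\RR(-I,0)$ only at $0$, so $Z_z=\ker L_a$.
\end{proof}

\begin{cor}\label{mono}
If the laws in $\mathscr L$ satisfy (H2), or (H3) with a fixed $\pi_0$, then $\ga^*\le\ga_0$.
\end{cor}

\begin{proof}
Suppose not, and let $T$ and $u$ be as above. Let $\theta(z,T)$ be the orthogonal projection onto the direction of $Z_z$ if $Z_z$ is a hyperplane, and $0$ otherwise. It is unchanged when $Z_z$ is translated, so it is constant by Lemmas \ref{tan} and \ref{01}. By Proposition \ref{linear}, there is then a deterministic $a$ with $Z_z=\ker L_a$ for almost every $(z,T)$. Since $\cJ_z\subseteq Z_z$, (R5) shows that $L_a(v-u)=0$ for all $v\in\cV$. This contradicts Proposition \ref{liou}.
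\end{proof}

\section{The Proofs of the Main Results}\label{s:end}
\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\beta>0$ and that $p$ is large. Replacing $F$ by $F(M+\cdot,\cdot)$ preserves the hypotheses, with $K_0+C|M|$ in place of $K_0$. So we may take $M=0$. Let $\ga:=2-\beta$, and choose $\ga_0\in(2-\beta_*,\ga)$. Let $\mathscr L$ be the class of all laws satisfying the hypothesis under consideration. By Proposition \ref{convex} or Corollary \ref{mono}, \eqref{gstar} holds with exponent $\ga$.

Since $\sigma(r_0)\le CK_0$, we get $\sigma(R)\le CK_0R^\ga$. By \eqref{sig}, the numbers $c_R$ converge to a limit $c_\infty$, with $|c_R-c_\infty|\le CK_0R^{\ga-2}$. By \eqref{cdep},
\[\|X_{R,c_\infty}\|_p\le CK_0R^{2-\beta}\qquad\text{for dyadic }R\ge r_0 .\]
The maximum principle gives $X_{R',c}\le2X_{R,c}$ for all real $R'\le R$, so the bound extends to all real $R\ge1$. In particular $c_\infty=\ol F(0)$, and \eqref{mainest} follows with $R=1/\ve$.
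\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $R:=1/\ve$ and $w:=w^\ve$. Fix $\psi\in C_c^\infty(Q_{1/2})$ with $0\le\psi\le1$ and $\psi=1$ on $Q_{1/4}$. Let $f:=\sum_k\xi_k\psi(\cdot-k)$, where the $\xi_k$ are independent.

First take fair signs $\xi_k$ and $F(M,z)=-\la\tr M-f(z)$. By symmetry $\ol F(0)=0$. Testing \eqref{corr} with $\psi(\cdot/r)$ for $r\in\{1,R\}$, and using Khintchine's inequality, we get
\[cr^{D/2}\le\EE\Big|\int f\,\psi(\cdot/r)\Big|\le Cr^{D-2}\,\EE\|w\|_{Q_R}.\]
This proves the theorem when $\beta_*=\min\{2,D/2\}$.

In the remaining case the equation is elliptic, and $\ka_0:=1-(d-1)\la/\La=2-\beta_*$ is positive. Take $\xi_k\in\{0,1\}$ with $\PP[\xi_k=1]=R^{-d}$, and $F(M,x)=\cM^-(M)-f(x)$. Let $\theta:=\ol F(0)$. With probability at least $c$, $f$ vanishes in $B_R$. Hence
\[\EE\|w\|_{B_R}\ge c|\theta|R^2 .\]
Also with probability at least $c$, we have $\xi_k=1$ for some $k\in B_{R/2}$. Let $g$ be smooth and equal to $|x|^{\ka_0}$ outside $B_{1/4}$. Then $\cM^-(-D^2g)=0$ outside $B_{1/4}$. For small $c_1>0$, the function $\phi:=c_1\big((R/2)^{\ka_0}-g(\cdot-k)\big)$ satisfies $\cM^-(D^2\phi)\le f$, and $\phi\le0$ on $\partial B_R$. By comparison, $w(k)\ge\phi(k)-C|\theta|R^2$. For large $R$ this gives
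\[\EE\|w\|_{B_R}\ge cR^{\ka_0}-C|\theta|R^2 .\]
The two lower bounds together imply that $\EE\|w\|_{B_R}\ge cR^{2-\beta_*}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bvp}]
We may assume that $p\ge m$ and that $\ve$ is small. Let $r:=\ve^{\beta/(\alpha+\beta)}$, which need not be dyadic, and $M_0:=K_0+\|u\|_{C^{2,\alpha}(\ol U)}$. Cover $\ol U$ by $O(r^{-D})$ cylinders $Q_{r/2}(z_i)$ which meet $U$ and have $z_i/\ve\in\ZZ^m$. Let $P_i$ be the second-order Taylor polynomial of $u$ at a point of $U\cap Q_{r/2}(z_i)$. Let $w_i$ be the approximate corrector for $M=D^2P_i$ in $Q_{r/\ve}(z_i/\ve)$.

Since $\partial_tP_i+\ol F(D^2P_i)=0$, the function $P_i+\ve^2w_i(\cdot/\ve)$ solves \eqref{het} in $Q_r(z_i)$. So $u^\ve-u$ has defect at most $X_i:=CM_0r^{2+\alpha}+\ve^2\sup|w_i|$ there. By Theorem \ref{main},
\[\|X_i\|_p\le CM_0\,r^2\big(r^\alpha+(\ve/r)^\beta\big)\le CM_0\,r^2\ve^{\alpha\beta/(\alpha+\beta)} .\]
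Lemma \ref{abp} completes the proof.
\end{proof}

\end{document}
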